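\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\Vin}{V^{\mathrm{in}}}
\newcommand{\uin}{u^{\mathrm{in}}}

\begin{document}

\title[]{The higher-order fractional Schr\"odinger equation at a fixed energy: Nonuniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the scattering amplitude of $(-\Delta)^s+q$ at a fixed positive energy does not determine $q$. This holds for every noninteger $s>0$ and in every dimension $n\ge2$, among real, smooth, compactly supported and arbitrarily small potentials. In fact, every small potential can be surrounded by a smooth coating, after which the amplitude no longer depends on it. Thus Novikov's uniqueness theorem has no fractional analogue. The same construction gives counterexamples for the fractional Calder\'on problem with boundary data on a ball.
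\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$, $s\in\R^+\setminus\mathbb Z$ and $k>0$, and let $q\in L^\infty(\R^n)$ be real and compactly supported. This paper concerns inverse scattering for the equation
\[
(-\Delta)^su+q(x)u=k^{2s}u\quad\text{in }\R^n .
\]
Denote by $\Phi_+$ the convolution kernel of $((-\Delta)^s-k^{2s}-i0)^{-1}$. If $q$ is small, then for each $\theta\in S^{n-1}$ there is a unique solution of $u_\theta=e^{ik\theta\cdot x}-\Phi_+*(qu_\theta)$. Up to a constant factor, the coefficient of the outgoing spherical wave in $u_\theta$ is the \emph{scattering amplitude}
\[
\mathcal A_q(\theta',\theta)=\int e^{-ik\theta'\cdot x}q(x)u_\theta(x)\,dx,\qquad \theta,\theta'\in S^{n-1}.
\]

Does $\mathcal A_q$, for one value of $k$, determine $q$? For $s=1$ it does. For noninteger $s$ the answer is negative. We write $B_r$ for the ball of radius $r$ centered at the origin.

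\begin{theorem}[Nonuniqueness at a fixed energy]\label{thm1}
Let $n\ge2$, $s\in\R^+\setminus\mathbb Z$, $k>0$, $0<\rho<\rho'$, $l\in\mathbb N$ and $\varepsilon>0$. There is $\varepsilon'>0$ with the following property. To each real $q$ supported in $\overline{B_\rho}$ with $\|q\|_{L^\infty}\le\varepsilon'$ one can associate a real potential
\[
W_q\in C_c^\infty(B_{\rho'}\setminus\overline{B_\rho}),\qquad \|W_q\|_{C^l}<\varepsilon,
\]
in such a way that $\mathcal A_{q+W_q}$ is the same function on $S^{n-1}\times S^{n-1}$ for all $q$.
\end{theorem}

In particular, every neighborhood of $0$ in $C_c^\infty(B_{\rho'};\R)$ contains uncountably many potentials with a common scattering amplitude.

Our second result concerns boundary measurements. Let $0<s<1$, $\Omega=B_{\rho'}$ and $\mathsf d(x)=\rho'^2-|x|^2$. For small $q$ compactly supported in $\Omega$ and $f\in C^\infty(\p\Omega)$, let $u$ be the large solution (see \cite{Ab} and Section~\ref{sec:maps}) of
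\[
(-\Delta)^su+qu=0\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^n\setminus\overline\Omega,\qquad \mathsf d^{1-s}u=f\ \text{ on }\p\Omega .
\]
The boundary Dirichlet-to-Neumann (DN) map is $\Lambda_qf=\p_\nu(\mathsf d^{1-s}u)|_{\p\Omega}$.

\begin{theorem}[Nonuniqueness from boundary data]\label{thm2}
Let $n\ge2$ and $0<s<1$, with $s\neq\frac12$ if $n$ is odd. Then the conclusion of Theorem~\ref{thm1} holds with $\Lambda_{q+W_q}$ in place of $\mathcal A_{q+W_q}$.
\end{theorem}

Both theorems describe a nonlinear effect, since both measurement maps have injective derivative at $q=0$. For instance, the derivative of $\mathcal A_q$ gives the entire function $\hat q$ on $B_{2k}$. The common amplitude in Theorem~\ref{thm1} is that of a nonzero background potential. We do not decide whether a nonzero real potential can have amplitude zero, nor the case excluded in Theorem~\ref{thm2}.

\subsection{Motivation and connection to the literature}
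Ghosh, Salo and Uhlmann \cite{GSU} proved that the exterior DN map of $(-\Delta)^s+q$, measured on open sets, determines $q$. A single input suffices \cite{GRSU}, and so does a single observation point \cite{HL}. Higher orders $s$ were treated in \cite{CMR}, linear local perturbations in \cite{CMRU}, and nonlinear ones by Covi, Lai and Yan \cite{CLY}, whose paper is our starting point. Recent results cover an unknown manifold together with a potential \cite{FKU}, and bounded conductivities \cite{UZ}. In all these works nonlocality makes the inverse problem easier. All of them also use sources or receivers filling an open subset of the ambient space.

In classical inverse problems the data are taken on a boundary or at infinity. There, for $s=1$, uniqueness is due to Sylvester and Uhlmann \cite{SU} and Novikov \cite{No} when $n\ge3$, and to Bukhgeim \cite{Bu} when $n=2$. Rellich's lemma converts far-field data into near-field data. Theorems~\ref{thm1} and~\ref{thm2} show that with such data nonlocality destroys uniqueness. The potentials we construct are distinguished by their exterior DN maps \cite{CMR}, so those maps cannot be recovered from the far field.

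The closest earlier results are positive ones. Uhlmann and Wang \cite{UW} recover the asymptotic expansion of a potential at infinity from fixed energy data for $(-\Delta)^{1/2}+q$ in $\R^3$. This gives no information on a compactly supported potential. Das, Ghosh and Ma \cite{DGM} recover $q$ from high energy data. For the fractional Laplace--Beltrami operator without a potential, see \cite{DP}. Ghosh \cite{Gh} studied large solutions on the ball, and proved uniqueness with boundary observations and sources in an exterior open set. To our knowledge, the two uniqueness questions answered here were open.

For local equations, nonuniqueness is known for singular media \cite{GLU}, for bounded measurable conductivities \cite{OA}, and for potentials without compact support \cite{GN}. Our proof borrows several ideas. Coatings that cancel finitely many modes appear in \cite{AKLL}, and a fixed point argument for finitely many far-field values in \cite{BCN}. Effective nonlocal interactions are produced by microstructure in \cite{CS}. Proposition~\ref{prop:channel} is a quantitative relative of the theorem of \cite{DSV} that $s$-harmonic functions have arbitrary jets. We prove it by reflection positivity, used for Riesz kernels in \cite{FL}.

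\subsection{Outline of the article}
The proof rests on a count of dimensions. Incident waves of angular degree at most $N$ form a space of dimension about $N^{n-1}$. We produce an arbitrary symmetric form on this space by modifying the potential in a thin shell, at a cost $e^{o(N)}$. The modification consists of tiny cells, each of which reads the incoming wave and radiates a multipole of order $p$. For $s=1$ only about $p^{n-1}$ such multipoles can be told apart from a distance, which forces $p\approx N$ and an exponential cost. For noninteger $s$ about $p^n$ of them can, so $p\approx N^{1-1/n}$ is enough. The error left in degrees above $N$ is exponentially small, and a slightly larger shell removes it.

Section~\ref{sec:pre} reduces both theorems to one statement about a bilinear form. Section~\ref{sec:lin} introduces an oscillating background and studies the first two linearizations there. Section~\ref{sec:proof} proves the theorems. The Appendix contains two proofs involving oscillatory integrals.

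\section{Preliminaries}\label{sec:pre}

We treat both problems together. In \emph{case (S)} we are in the setting of Theorem~\ref{thm1}. In \emph{case (B)} we are in that of Theorem~\ref{thm2}, and we put $k=0$. After a dilation we may assume that $\rho<1<\rho'$ and that $k^2$ is not a Dirichlet eigenvalue of $B:=B_1$. Let $B'=B_{(1+\rho')/2}$.

\subsection{Function spaces and notation}
We write $\la\cdot,\cdot\ra$ for the bilinear $L^2$ pairing, $\|f\|_r=\|f\|_{L^2(B_r)}$ and $D=-i\p$. The projection onto spherical harmonics of degree $\ell$ in the angular variable is $\Pi_\ell$. On the cone $\mathcal C=\{(\eta,\omega)\in\R^{n-1}\times\R:\omega>|\eta|\}$ we put $\lambda=\omega^2-|\eta|^2$.

For a polynomial $P$, let $|P|$ be the Euclidean norm of its coefficients. In degree at most $m$, the following are comparable up to factors $C^m$: the norm $|P|$, the $L^2$ and $L^\infty$ norms on a fixed ball, and the maximum on the grid $\{0,\frac1m,\dots,1\}^n$. We also use Markov's inequality $\sup_B|\nabla P|\le Cm^2\sup_B|P|$.

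\subsection{The forward problem}
Let $g(\xi)=(|\xi|^{2s}-k^{2s})^{-1}$. Cauchy's formula in $\mathbb C\setminus(-\infty,0]$ gives
\begin{equation}\label{pf}
\frac1{z^s-k^{2s}}=\sum_\nu\frac{c_\nu}{z-z_\nu}+\int_0^\infty\frac{\varrho(\lambda)\,d\lambda}{z+\lambda},\qquad
\varrho(\lambda)=\frac{\sin\pi s}{\pi}\,\frac{\lambda^s}{|\lambda^se^{i\pi s}-k^{2s}|^2}.
\end{equation}
In case (S) the poles are $z_\nu=k^2e^{2\pi i\nu/s}$ with $\nu\in\mathbb Z$, $|\nu|<s/2$. In case (B) there are none. The polynomial $Z(z)=\prod_\nu(z-z_\nu)$ is real. Since $s\notin\mathbb Z$, \emph{the function $Z(-\lambda)\varrho(\lambda)$ does not vanish for $\lambda>0$.}

In case (S) let $\Phi=\operatorname{Re}\Phi_+$ and $G(x,y)=\Phi(x-y)$. In case (B) let $\Phi$ be the Riesz kernel of $(-\Delta)^{-s}$, and let $G$ be the Green function of $\Omega$, which is \cite{BGR}
\begin{equation}\label{green}
G(x,y)=c_{n,s}\int_0^{\mathsf d(x)\mathsf d(y)/\rho'^2}\frac{t^{s-1}\,dt}{(t+|x-y|^2)^{n/2}} .
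\end{equation}
The same integral over $(0,\infty)$ equals $\Phi(x-y)$.

\begin{lemma}\label{lem:G}
The kernel $G$ is real, symmetric and $O(n)$-invariant, and defines a bounded operator on $L^2(B)$ and on $L^\infty(B)$. Moreover:
\begin{enumerate}
\item[(i)] For $x\ne y$ in $B'$, $G$ extends holomorphically to the complex $c|x-y|$-neighborhood of $(x,y)$, where it is bounded by $C|x-y|^{-n}$.
\item[(ii)] $G$ differs from $\Phi(x-y)$, and from the kernel of $g(D)1_{|D|\ge2k+1}$, by functions that are real analytic near $\overline{B'}\times\overline{B'}$.
\item[(iii)] For $x=(x',x_n)$ with $x_n>0$,
\[
Z(-\Delta)\Phi(x)=(2\pi)^{1-n}\int_{\mathcal C}e^{i\eta\cdot x'-\omega x_n}Z(-\lambda)\varrho(\lambda)\,d\eta\,d\omega .
\]
\item[(iv)] If $\frac12\le r<r'\le1$ and $f$ is supported in $B_r$, then
\[
\|\Pi_\ell Gf\|_{L^2(B\setminus B_{r'})}\le C\big(\ell+(r'-r)^{-1}\big)^{n+1}(r/r')^\ell\|f\|_r .
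\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_\lambda(x)=(2\pi)^{-n/2}(\sqrt\lambda/|x|)^{n/2-1}K_{n/2-1}(\sqrt\lambda|x|)$ be the kernel of $(-\Delta+\lambda)^{-1}$. By \eqref{pf}, $\Phi$ is the sum of $\int\varrho(\lambda)Y_\lambda\,d\lambda$ and of radial fundamental solutions of the operators $-\Delta-z_\nu$. This shows that $\Phi$ is locally integrable. It also shows that $\Phi$ is a holomorphic function of $z=|x|^2$ in $\operatorname{Re}z>0$, of size $O(|z|^{-n/2})$ for bounded $z$. Together with \eqref{green}, this gives the first assertions and (i). Part (ii) follows from \eqref{green}, because $\hat\Phi-g1_{|\xi|\ge2k+1}$ has compact support.

For (iii), the operator $Z(-\Delta)$ annihilates the pole terms away from $0$. In the remaining integral insert $Y_\lambda(x)=(2\pi)^{1-n}\int e^{i\eta\cdot x'-\omega x_n}(2\omega)^{-1}d\eta$, where $\omega=(|\eta|^2+\lambda)^{1/2}$.

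For (iv), fix $|y|\le r$ and $|x|\ge r'$, and regard $G$ as a function of the angle $\vartheta$ between $x$ and $y$. Put $\epsilon=\min\{(\ell+1)^{-1},\frac12\log(r'/r)\}$. In the strip $|\operatorname{Im}\vartheta|\le\log(r'/r)-\epsilon$, the real part of $|x|^2+|y|^2-2|x||y|\cos\vartheta$ is at least $c\epsilon^2$. So $G$ is holomorphic and $O(\epsilon^{-n})$ there. Truncating its Fourier series, we approximate $G$ within $C\epsilon^{-n-1}(r/r')^\ell$ by a polynomial in $\cos\vartheta$ of degree less than $\ell$. Such a polynomial is annihilated by $\Pi_\ell$.
\end{proof}

Let $\cH^\ell$ be the space of \emph{incident waves} $\phi_\ell(|x|)Y(x)$, where $Y$ is a real harmonic polynomial, homogeneous of degree $\ell$. In case (S), $\phi_\ell$ is the Bessel factor for which the wave solves $(\Delta+k^2)v=0$ and $\phi_\ell(0)=1$. It tends to $1$ locally uniformly as $\ell\to\infty$. In case (B) the factor is $\mathsf d^{s-1}$. Put $\cH_N=\bigoplus_{\ell\le N}\cH^\ell$. This sum is orthogonal in every $L^2(B_r)$, and $\dim\cH_N\approx N^{n-1}$. We need three facts.

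\begin{enumerate}
\item[(H1)] $C^{-1}r^\ell\|v\|_1\le\|v\|_r\le Cr^\ell\|v\|_1$ for $v\in\cH^\ell$ and $\frac12\le r\le(1+\rho')/2$.
\item[(H2)] For large $N$ and $\frac12\le r\le1$, each $v\in\cH_N$ is holomorphic and bounded by $CN^n\|v\|_r$ in the complex $c/N$-neighborhood of $B_r$.
\item[(H3)] $\|v\|_{L^\infty(B_r)}\le C_0\|v\|_{L^\infty(\p B_r)}$ for $v\in\cH_N$ and $r$ near $1$, with $C_0\ge1$ independent of $N$.
\end{enumerate}

The first is a direct computation. The second follows from $\|v\|_{r+1/N}\le C\|v\|_r$ and interior estimates. In case (B), the third is the maximum principle. In case (S), $v(r\,\cdot)$ is obtained from the harmonic extension of its boundary values by applying $(I-k^2r^2(-\Delta_{\rm Dir})^{-1})^{-1}$. This operator is uniformly bounded on $C(\overline B)$ for $r$ near $1$.

\subsection{The measurement maps}\label{sec:maps}
Fix $\varepsilon_0>0$ so that $\varepsilon_0\|G\|\le1/(8C_0)$ on $L^2(B)$ and on $L^\infty(B)$. In case (S) we also require $\varepsilon_0\|\Phi_+*\|\le1/2$ on $L^2(B)$. A potential $V$ is \emph{admissible} if it is real, supported in $\overline B$, and $\|V\|_\infty\le\varepsilon_0$. For such $V$ put
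\[
U_V=(I+GV)^{-1},\qquad G_V=U_VG,\qquad M_V(v,v')=\la VU_Vv,v'\ra .
\]
Both $G_V$ and $M_V$ are real and symmetric. Suppose that $V$ and $V+W$ are admissible and that $W$ is supported in $\overline{B_r}$. Write $u=U_Vv$ and $u'=U_Vv'$. The identity $U_{V+W}=U_V-G_VWU_{V+W}$ gives
\begin{align}
\|U_{V+W}v\|_r&\le2\|u\|_r,\label{local}\\
(M_{V+W}-M_V)(v,v')&=\la WU_{V+W}v,u'\ra\label{aless}\\
&=\la Wu,u'\ra-\la Wu,G_VWu'\ra+O(\|W\|_\infty^3\|u\|_r\|u'\|_r).\label{taylor}
\end{align}

\begin{lemma}\label{lem:red}
If $V,V'$ are admissible and $M_V=M_{V'}$ on every $\cH_N$, then $\mathcal A_V=\mathcal A_{V'}$ in case (S), and $\Lambda_V=\Lambda_{V'}$ in case (B).
\end{lemma}

\begin{proof}
In case (S), let $Hf=\int_{S^{n-1}}e^{ik\theta\cdot x}f(\theta)\,d\theta$. This operator maps spherical harmonics of degree $\ell$ into the complexification of $\cH^\ell$. Hence $X=H^*VU_VH$ is the same for $V$ and $V'$. On $B$ we have $\Phi_+*=G+icHH^*$ with $c$ real. The operator with kernel $\mathcal A_V$ is therefore $X(I+icX)^{-1}$.

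In case (B), let $v_f$ be $\mathsf d^{s-1}$ times the harmonic extension of $f$. It is the integral of $f$ against the Martin kernel $c\,\mathsf d(y)^s|x-y|^{-n}$, $x\in\p\Omega$, and so it is $s$-harmonic in $\Omega$. The large solution is $u=v_f-G(Vu)$. By \eqref{green}, for $y\in\overline B$ the function $G(x,y)/\mathsf d(x)^s$ is smooth in $x$ near $\p\Omega$, and on $\p\Omega$ it is a constant multiple of the Martin kernel. Thus $\la(\Lambda_V-\Lambda_0)f,f'\ra=c\,M_V(v_f,v_{f'})$. The claim follows from the density of spherical harmonics.
\end{proof}

\subsection{Scales}
Let $L>6n$ be a large integer, to be fixed in the proof of Proposition~\ref{prop:channel}. For large $j$ set
\begin{gather*}
d_j=100^{-j},\qquad r_j=1-d_j,\qquad N_j=d_j^{-L},\qquad \tau_j=e^{-3d_jN_{j-1}},\\
\delta_j=2^{-\lceil N_j^{1/(3n)}\rceil},\qquad h_j=\delta_j^2,\qquad m_j=\lceil N_j^{1-1/(4n)}\rceil .
\end{gather*}
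We omit the index when it is $j$, and all statements are for $j$ large. The notation $X\lessapprox Y$ means $X\le\tau^{-o(1)}Y$ as $j\to\infty$. A quantity is \emph{negligible} if it is $O(\tau^A)$ for every $A$. These bounds are always uniform in the potentials, points and normalized functions involved. Since $\log(1/\tau)$ is a constant multiple of $dN=N^{1-1/L}$, for every $C$ we have
\begin{equation}\label{scales}
N^{Cm}+h^{-CN^{1-1/(2n)}}+e^{Cd^2N}\lessapprox1,\qquad e^{CdN}=\tau^{-O(1)},
\end{equation}
while $e^{-N}$ and $(C\delta)^m$ are negligible.

\section{Linearization}\label{sec:lin}

\subsection{The background potential}
Fix a radial $\beta\in C_c^\infty(B)$ with $0\le\beta\le1$, $\beta=1$ on $B_{1/2}$, and $|\p^\alpha\beta|\le(C|\alpha|^2)^{|\alpha|}$ for $\alpha\ne0$. Mollifying the indicator of a shell with $\beta$, we obtain a radial function $0\le\chi_j\le1$ that is supported in $\{r-8d^2<|x|<r\}$, equals $1$ on $\{r-7d^2\le|x|\le r-d^2\}$, and satisfies $|\p^\alpha\chi_j|\le(C|\alpha|^2d^{-2})^{|\alpha|}$ for $\alpha\neq0$. Define
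\begin{gather*}
K_0=N^{10}/h,\qquad \mathcal K=K_0\big(e_n+N^{-2}\{0,\tfrac1{10m},\dots,1\}^n\big),\\
w_j(x)=\beta(x/h)\sum_{K\in\mathcal K}2\cos(K\cdot x),\qquad
R_j(x)=\tau\chi_j(x)\sum_{z\in\delta\mathbb Z^n}w_j(x-z).
\end{gather*}
Then $\|R_j\|_{C^l}\lessapprox\tau_j$ for each fixed $l$. Hence $R_{\ge j}=\sum_{i\ge j}R_i$ is smooth and supported in $\overline B$, and it obeys the same bound.

Call $Q_z=B(z,h)$ a \emph{cell} if $z\in\delta\mathbb Z^n$ and $\chi_j=1$ on $Q_z$. Put $R_z=\tau w_j(\cdot-z)$ and $S_z=(I+GR_z)^{-1}$, acting on $L^2(Q_z)$. Let $\cP_z\subset L^2(Q_z)$ be the space of real polynomials of degree at most $m$, and $\pi_z$ the orthogonal projection onto it.

The background has two properties, both proved in the Appendix. The first is that the linearized response of a cell can be prescribed.

\begin{prop}\label{prop:cell}
For each cell there is a linear map $a\mapsto W_z(a)$ from symmetric operators on $\cP_z$ to $C_c^\infty(Q_z;\R)$ such that
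\[
\pi_zS_z^tW_z(a)S_z\pi_z=a,\qquad \|W_z(a)\|_{C^l}\lessapprox\tau^{-1}\|a\|\quad\text{for each fixed }l .
\]
\end{prop}

The second is that the background does not let waves of high degree penetrate much further than they do in free space.

\begin{prop}\label{prop:leak}
For $\ell\le N_j$ and $v\in\cH^\ell$,
\[
\|U_{R_{\ge j}}v-v\|_{r_{j-1}}\lessapprox\tau_j\,(r_{j-1}/r_j)^\ell\,\|v\|_1 .
\]
\end{prop}

We have $r_j^{-N_{j-1}}\le\tau_j^{-2/5}$ and $(r_{j-1}/r_j^2)^{N_{j-1}}\le\tau_j^{32}$. Using (H1) and summing over $\ell$, we deduce
\begin{align}
\|U_{R_{\ge j}}v-v\|_{r_{j-1}}&\le\tau_j^{1/2}\|v\|_{r_{j-1}}&&\text{for }v\in\cH_{N_{j-1}},\label{low}\\
\|U_{R_{\ge j}}v\|_{r_{j-1}}&\le\tau_j^{30}\|v\|_{r_j}&&\text{for }v\in\textstyle\bigoplus_{N_{j-1}<\ell\le N_j}\cH^\ell .\label{high}
\end{align}

\subsection{Interaction between cells}
Let $J=\dim\cH_N$, $r^\flat=r-6d^2$ and $r^\sharp=r-2d^2$. Let $X^\flat$ and $X^\sharp$ be the sets of points of $\delta\mathbb Z^n$ within distance $\sqrt n\,\delta$ of $\p B_{r^\flat}$ and $\p B_{r^\sharp}$, respectively. All these points are centers of cells. The next result is where we use that $s$ is not an integer.

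\begin{prop}\label{prop:channel}
Suppose that $L$ is large enough, and let $\Vin$ be admissible and supported in $\overline{B_{r_{j-1}}}$. For each $x\in X^\flat$ there is a subspace $\cE_x\subset\cP_x$ of dimension at least $4J$ such that
\[
\|\psi\|_{L^2(Q_x)}\lessapprox\|G_{\Vin}\psi\|_{L^2(Q_y)}\qquad\text{for all }\psi\in\cE_x,\ y\in X^\sharp .
\]
\end{prop}

\begin{proof}
Rotate the coordinates so that $x=|x|e_n$. Choose $p\approx N^{1-1/n}$ so that the real polynomials $P$ whose monomials have degrees in $[p,2p]$ form a space of dimension at least $4J$. Outside $\overline{B_{r_{j-1}}}$, the operator $G_{\Vin}$ has the kernel
\[
G_{\Vin}(y,x)=G(y,x)-\la G(y,\cdot),\Vin U_{\Vin}G(\cdot,x)\ra ,
\]
and this formula makes sense for $x,y\in B'$. Let $t=c_1d$, with $c_1$ a small constant. For $|P|=1$ define $F(y)=P(\frac tp\p_x)G_{\Vin}(y,x)$.

\textbf{Step 1 (A lower bound near $x$).}
By Lemma~\ref{lem:G}(i) and (ii), $G_{\Vin}(y,x)=\Phi(y-x)+H(y,x)$, where $H$ is holomorphic and $O(d^{-2n})$ in the complex $cd$-neighborhood of $(x,x)$. Put $\tilde P(\zeta',\zeta_n)=P(\zeta',-\zeta_n)$, and evaluate $\tilde P(\frac tp\p)Z(-\Delta)F$ at $y_0=x+te_n$. By Lemma~\ref{lem:G}(iii), the contribution of $\Phi$ is
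\[
(2\pi)^{1-n}\int_{\mathcal C}\big|P\big(\tfrac tp(i\eta,\omega)\big)\big|^2e^{-\omega t}Z(-\lambda)\varrho(\lambda)\,d\eta\,d\omega .
\]
The integrand has constant sign. On the ball $|\frac tp(\eta,\omega)-2e_n|<\frac12$ we have $e^{-\omega t}\ge e^{-3p}$ and $|Z(-\lambda)\varrho(\lambda)|\ge N^{-C}$. So the integral has modulus at least $C_1^{-p}$, with $C_1$ independent of $c_1$.

The derivatives falling on $H$ have total order at least $2p$. By Cauchy's estimates they contribute at most $N^C(Cc_1)^{2p}$. Fix $c_1$ so small that this is less than $\frac12C_1^{-p}$. Then, by Cauchy's estimates again, $\sup|F|\ge N^{-Cp}$ on the complex ball of radius $c't$ about $y_0$, for any fixed small $c'>0$.

\textbf{Step 2 (Propagation).}
Let $y_1\in B'$ satisfy $|y_1|-|x|\ge d^2$. By Lemma~\ref{lem:G}(i), $F$ is holomorphic and bounded by $N^{Cp}$ on the complex ball of radius $c(|y_1|-|x|)$ about $y_1$. Join $y\in X^\sharp$ to $y_0$ by moving radially to a fixed sphere between $\p B$ and $\p B'$, then along that sphere, and then radially back. This path is covered by a chain of $O(\log(1/d))$ complex balls, whose radii are a small fixed multiple of $|y_1|-|x|$, where $y_1$ is the center.

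Hadamard's three circles theorem, applied on complex lines, propagates smallness from each ball to the next with a fixed H\"older exponent. The total exponent is at least $d^{C_2}$, where $C_2$ does not depend on $L$. By Step 1,
\[
\sup\{|F(\zeta)|:\zeta\in\mathbb C^n,\ |\zeta-y|\le c'd^2\}\ge\exp(-Cd^{-C_2}p\log N).
\]

Now fix $L>\max\{6n,4nC_2\}$ and put $p'=\lceil N^{1-1/(2n)}\rceil$. The right side is then $e^{-o(p')}$. On this ball, $F$ differs from its Taylor polynomial of degree $p'$ by at most $N^{Cp}2^{-p'}$. Hence $|\p^\alpha F(y)|\ge e^{-p'}$ for some $|\alpha|\le p'$. By \eqref{scales}, the Taylor polynomial of degree $m$ at $y$ has $L^2(Q_y)$ norm at least $\tau^{o(1)}$. It differs negligibly from $F$ on $Q_y$. Thus $1\lessapprox\|F\|_{L^2(Q_y)}$.

\textbf{Step 3 (From multipoles to polynomials).}
Define $\psi_P\in\cP_x$ by $\la\psi_P,f\ra=P(\frac tp\p)f(x)$ for $f\in\cP_x$. The map $P\mapsto\psi_P$ is injective, and $\|\psi_P\|\lessapprox|P|$ by Markov's inequality and \eqref{scales}. For $y'\in Q_y$, the function $G_{\Vin}(y',\cdot)$ is holomorphic and $O(N^C)$ within distance $cd^2$ of $x$. On $Q_x$ it therefore differs negligibly from its Taylor polynomial of degree $m$. So $G_{\Vin}\psi_P-F$ is negligible on $Q_y$. We take $\cE_x$ to be the space of all $\psi_P$.
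\end{proof}

We will need multipoles that do not interact with each other, but can all be told apart at every point of a given list.

\begin{lemma}\label{lem:gibbs}
Let $\cE_1,\dots,\cE_J$ be Euclidean spaces of dimension $3J$, and let $b_{ii'}$ be a bilinear form on $\cE_i\times\cE_{i'}$ for $i<i'$. For $1\le\nu\le J$, let $\mathcal U_\nu$ be a subspace of dimension at most $J$ of a Euclidean space $\mathcal F_\nu$. Let $T_{\nu i}:\cE_i\to\mathcal F_\nu$ be linear maps with $|T_{\nu i}\psi|\ge\kappa|\psi|$, where $\kappa>0$. Then there are $\psi_i\in\cE_i$ and $\varphi_{\nu i}\in\mathcal U_\nu^\perp$ such that
\[
|\psi_i|\le4J,\qquad|\varphi_{\nu i}|\le4J^2/\kappa,\qquad b_{ii'}(\psi_i,\psi_{i'})=0,\qquad\la\varphi_{\nu i},T_{\nu i'}\psi_{i'}\ra=\delta_{ii'} .
\]
\end{lemma}

\begin{proof}
For $\Theta>0$, choose $(\psi_1,\dots,\psi_J)$ at random, with density proportional to
\[
\exp\Big(-\frac12\sum_i|\psi_i|^2-\frac\Theta2\sum_{i<i'}b_{ii'}(\psi_i,\psi_{i'})^2\Big).
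\]
Given the other vectors, $\psi_i$ is a centered Gaussian with covariance $(I+\Theta A^tA)^{-1}$. Here $A:\cE_i\to\R^{J-1}$ lists the forms that involve $\psi_i$. It follows that $\mathbb E\sum|\psi_i|^2\le3J^2$ and $\mathbb E\sum b_{ii'}(\psi_i,\psi_{i'})^2\le J^2/\Theta$.

Let $\mathcal Z_{\nu i}=\mathcal U_\nu+\operatorname{span}\{T_{\nu i'}\psi_{i'}:i'\ne i\}$, and condition again on the vectors other than $\psi_i$. Since $\dim\mathcal Z_{\nu i}<2J<\dim\ker A$, there is a unit vector $e\in\ker A$ with $T_{\nu i}e\perp\mathcal Z_{\nu i}$. The component of $\psi_i$ along $e$ is a standard Gaussian, independent of the remaining components. Pairing $T_{\nu i}\psi_i$ with $T_{\nu i}e$, we see that
\begin{equation}\label{dist}
\operatorname{dist}(T_{\nu i}\psi_i,\mathcal Z_{\nu i})\ge\kappa/(4J^2)
\end{equation}
fails with probability at most $1/(4J^2)$.

So with probability at least $1/4$, \eqref{dist} holds for all $\nu,i$, while $\sum|\psi_i|^2\le12J^2$ and $\sum b_{ii'}(\psi_i,\psi_{i'})^2\le4J^2/\Theta$. Let $\Theta\to\infty$ and pass to a convergent subsequence. Condition \eqref{dist} persists, because the distance is an infimum of continuous functions. Finally, let $\varphi_{\nu i}$ be the component of $T_{\nu i}\psi_i$ orthogonal to $\mathcal Z_{\nu i}$, divided by its squared length.
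\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Matching finitely many degrees}
We give $\cH_{N_j}$ the norm $\|\cdot\|_{r_j}$, and bilinear forms on it the corresponding norm.

\begin{prop}\label{prop:step}
Let $V=\Vin+R_{\ge j}$, where $\Vin$ is real and supported in $\overline{B_{r_{j-1}}}$, and $\|V\|_\infty\le\varepsilon_0/2$. Let $\mathfrak e$ be a real symmetric form on $\cH_{N_j}$ with $\|\mathfrak e\|\le\tau_j^{19}$. Then there is $W\in C_c^\infty(B_{r_j}\setminus\overline{B_{r_{j-1}}};\R)$ such that
\[
M_{V+W}-M_V=\mathfrak e\ \text{ on }\cH_{N_j},\qquad \|W\|_{C^l}\lessapprox\tau_j^7\quad\text{for each fixed }l .
\]
\end{prop}

\begin{proof}
Let $v,v'\in\cH_N$ be unit vectors, and put $u=U_Vv$, $u'=U_Vv'$ and $\uin=U_{\Vin}v$. By \eqref{low} at level $j+1$ and \eqref{local}, $\|u\|_r\le C$. Moreover,
\[
u=U_{R_{\ge j+1}}v-G_{R_{\ge j+1}}(\Vin+R_j)u=v-G\Vin u+O(\tau^{1-o(1)})\quad\text{in }L^2(B_r).
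\]
Therefore
\begin{equation}\label{uin}
\|u-\uin\|_r\lessapprox\tau .
\end{equation}

\textbf{Step 1 (Reduction to matrices).}
On a cell $Q_z$ we have $u=S_zF_z$, where $F_z=v-G(V-R_z)u$. The potential $V-R_z$ vanishes on $B(z,\delta/2)$, and $\|u\|_1\le e^{CdN}$. By Lemma~\ref{lem:G}(i) and (H2), $F_z$ is holomorphic and bounded by $\tau^{-O(1)}$ within distance $c\delta$ of $z$. Since $h/\delta=\delta$, it differs negligibly on $Q_z$ from
\[
E_zv:=\pi_zF_z .
\]

For $z\ne z'$, define $\Gamma_{zz'}$ by $1_{Q_z}G_V1_{Q_{z'}}=S_z\Gamma_{zz'}S_{z'}^t$. If $f$ is supported in $Q_{z'}$, then $S_z^{-1}G_Vf=G(f-(V-R_z)G_Vf)$ on $Q_z$, and the source vanishes on $B(z,\delta/2)$. As before, $(I-\pi_z)\Gamma_{zz'}$ is negligible. By symmetry, so is $\Gamma_{zz'}(I-\pi_{z'})$.

Consequently, for operators $a,a'$ of norm $\tau^{-O(1)}$, Proposition~\ref{prop:cell} gives the following identities up to negligible errors:
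\begin{align}
\la W_z(a)u,u'\ra&=\la aE_zv,E_zv'\ra,\label{first}\\
\la W_z(a)u,G_VW_{z'}(a')u'\ra&=\la aE_zv,\Gamma_{zz'}a'E_{z'}v'\ra\qquad(z\ne z'),\label{second}\\
\la W_z(a)u,G_VW_z(a)u'\ra&=\la\hat aE_zv,E_zv'\ra .\label{self}
\end{align}
Here $\hat a=\pi_zS_z^tW_z(a)G_VW_z(a)S_z\pi_z$ is symmetric, and $\|\hat a\|\lessapprox\tau^{-2}\|a\|^2$. Note also that $\|\Gamma_{zz'}-1_{Q_z}G_{\Vin}1_{Q_{z'}}\|\lessapprox\tau$. So Proposition~\ref{prop:channel} yields
\begin{equation}\label{chan}
\|\psi\|\lessapprox\|\pi_y\Gamma_{yx}\psi\|\qquad(\psi\in\cE_x,\ x\in X^\flat,\ y\in X^\sharp).
\end{equation}

\textbf{Step 2 (Sampling).}
Let $\mathbf e_z\in\cP_z$ be the constant $|Q_z|^{-1}$, so that $\|\mathbf e_z\|\lessapprox1$. Put $\sigma_z(v)=\la\mathbf e_z,E_zv\ra$. By \eqref{uin}, $\sigma_z(v)$ is the mean of $\uin$ over $Q_z$, up to an error $O(\tau^{1-o(1)})$.

By (H3) and the choice of $\varepsilon_0$, we have $\sup_{\p B_{r^\flat}}|\uin|\ge c\|v\|_{r^\flat}$. By (H2) and Lemma~\ref{lem:G}(i), $|\nabla\uin|\le N^C\|v\|_{r^\flat}$ within distance $c/N$ of that sphere. Finally, $\|v\|_{r^\flat}\ge ce^{-7d^2N}$ by (H1). Hence $1\lessapprox\max_{x\in X^\flat}|\sigma_x(v)|$.

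Choose $x_1,\dots,x_J\in X^\flat$ to maximize $|\det(\sigma_{x_1},\dots,\sigma_{x_J})|$. By Cramer's rule, every $\sigma_x$ with $x\in X^\flat$ is a combination of the $\sigma_{x_i}$ with coefficients of modulus at most $1$. So the $\sigma_{x_i}$ form a basis of $\cH_N^*$, whose dual basis has norms $\lessapprox1$. Choose $y_1,\dots,y_J\in X^\sharp$ in the same way. Every bilinear form $\mathfrak m$ on $\cH_N$ then has a unique expansion
\[
\mathfrak m(v,v')=\sum_{i,\nu}\mathfrak m_{i\nu}\,\sigma_{x_i}(v)\sigma_{y_\nu}(v'),\qquad|\mathfrak m_{i\nu}|\lessapprox\|\mathfrak m\| .
\]

\textbf{Step 3 (The perturbation).}
Let $\cE_i$ be a $3J$-dimensional subspace of $\cE_{x_i}\cap(\operatorname{ran}E_{x_i})^\perp$. Apply Lemma~\ref{lem:gibbs} with
\[
b_{ii'}(\psi,\psi')=\la\psi,\Gamma_{x_ix_{i'}}\psi'\ra,\quad\mathcal F_\nu=\cP_{y_\nu},\quad\mathcal U_\nu=\operatorname{ran}E_{y_\nu},\quad T_{\nu i}=\pi_{y_\nu}\Gamma_{y_\nu x_i}.
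\]
By \eqref{chan}, the resulting vectors $\psi_i$ and $\varphi_{\nu i}$ have norms $\lessapprox1$. For a symmetric form $\mathfrak m$, put $\varphi_\nu=-\frac12\sum_i\mathfrak m_{i\nu}\varphi_{\nu i}$ and
\[
a_i=\psi_i\otimes\mathbf e_{x_i}+\mathbf e_{x_i}\otimes\psi_i,\qquad a'_\nu=\varphi_\nu\otimes\mathbf e_{y_\nu}+\mathbf e_{y_\nu}\otimes\varphi_\nu .
\]
Since $\psi_i\perp\operatorname{ran}E_{x_i}$ and $\varphi_\nu\perp\operatorname{ran}E_{y_\nu}$,
\begin{equation}\label{action}
a_iE_{x_i}v=\sigma_{x_i}(v)\psi_i,\qquad a'_\nu E_{y_\nu}v=\sigma_{y_\nu}(v)\varphi_\nu .
\end{equation}

For $\|\mathfrak m\|\le2\tau^{19}$, define $W=W^{(1)}+W^{(2)}+W^{(3)}$ by
\[
W^{(1)}=\tau^8\sum_iW_{x_i}(a_i),\quad W^{(2)}=\tau^{16}\sum_iW_{x_i}(\hat a_i),\quad W^{(3)}=\tau^{-8}\sum_\nu W_{y_\nu}(a'_\nu).
\]
In each $C^l$, these three terms are $\lessapprox\tau^7$, $\tau^{13}$ and $\tau^{10}$, respectively. Insert $W$ into \eqref{taylor}. Up to negligible errors, the terms behave as follows.
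\begin{itemize}
\item The terms linear in $W^{(1)}$ and in $W^{(3)}$ vanish, by \eqref{first} and \eqref{action}.
\item In $\la W^{(1)}u,G_VW^{(1)}u'\ra$, the terms with $i\ne i'$ vanish, by \eqref{second} and because $b_{ii'}(\psi_i,\psi_{i'})=0$. The terms with $i=i'$ cancel against $\la W^{(2)}u,u'\ra$, by \eqref{first} and \eqref{self}.
\item The two cross terms between $W^{(1)}$ and $W^{(3)}$ add up to
\[
-\sum_{i,\nu}\la\varphi_\nu,T_{\nu i}\psi_i\ra\big(\sigma_{x_i}(v)\sigma_{y_\nu}(v')+\sigma_{x_i}(v')\sigma_{y_\nu}(v)\big)=\mathfrak m(v,v').
\]
\item All other quadratic terms are $\lessapprox\tau^{20}$, and the remainder is $\lessapprox\tau^{21}$.
\end{itemize}

Thus $M_{V+W}-M_V=\mathfrak m+\mathfrak r(\mathfrak m)$ on $\cH_N$, where $\mathfrak r$ is continuous, takes values in symmetric forms, and satisfies $\|\mathfrak r(\mathfrak m)\|\le\tau^{19}$. The map $\mathfrak m\mapsto\mathfrak e-\mathfrak r(\mathfrak m)$ sends the ball $\|\mathfrak m\|\le2\tau^{19}$ into itself. By Brouwer's theorem it has a fixed point, and this gives the required $W$.
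\end{proof}

\subsection{Matching all degrees}

\begin{proof}[Proof of Theorems~\ref{thm1} and~\ref{thm2}]
We may assume that $\varepsilon<\varepsilon_0/4$. Choose $j_0$ so large that $r_{j_0-1}>\rho$ and all preceding statements hold for $j\ge j_0$. We also require that the $C^l$ norm of $R:=R_{\ge j_0}$, plus the sum over $j\ge j_0$ of the $C^l$ bounds in Proposition~\ref{prop:step}, be less than $\varepsilon$.

Let $V_{j_0-1}=q+R$. By \eqref{aless}, we can choose $\varepsilon'<\varepsilon_0/4$ so that $\|M_{V_{j_0-1}}-M_R\|\le\tau_{j_0}^{19}$ on $\cH_{N_{j_0}}$ whenever $\|q\|_\infty\le\varepsilon'$.

Suppose that $V_{j-1}$ has been constructed, that it equals $R$ outside $\overline{B_{r_{j-1}}}$, and that
\begin{equation}\label{ind}
\|M_{V_{j-1}}-M_R\|\le\tau_j^{19}\quad\text{on }\cH_{N_j}.
\end{equation}
Proposition~\ref{prop:step} gives $W_j$ such that $V_j=V_{j-1}+W_j$ satisfies $M_{V_j}=M_R$ on $\cH_{N_j}$. We check \eqref{ind} at the next level. Both $V_j$ and $R$ equal $R_{\ge j+1}$ outside $\overline{B_{r_j}}$. So \eqref{aless} and \eqref{local} give
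\[
|(M_{V_j}-M_R)(v,v')|\le C\|U_{R_{\ge j+1}}v\|_{r_j}\|U_{R_{\ge j+1}}v'\|_{r_j}.
\]
Split $v,v'\in\cH_{N_{j+1}}$ into their parts of degree at most $N_j$ and of degree above $N_j$. The pairing of the two low parts vanishes. By \eqref{low} and \eqref{high}, each of the other three pairings is at most $C\tau_{j+1}^{30}\|v\|_{r_{j+1}}\|v'\|_{r_{j+1}}$. This proves \eqref{ind} with $j+1$ in place of $j$.

The series $W_q=R+\sum_{j\ge j_0}W_j$ converges in every $C^{l'}$, $l'\in\mathbb N$. Its sum is real, is supported in $\{r_{j_0-1}\le|x|\le1\}$, and satisfies $\|W_q\|_{C^l}<\varepsilon$. Since $V_j\to q+W_q$ uniformly, $M_{q+W_q}=M_R$ on every $\cH_N$. The potential $R$ does not depend on $q$, so Lemma~\ref{lem:red} completes the proof.
\end{proof}

\appendix
\section{Proofs of Propositions~\ref{prop:cell} and~\ref{prop:leak}}

\subsection{Oscillating sources}
There is $c_0>0$ such that, for large $|K|$, the function $g(K+\cdot)$ is holomorphic and bounded by $1$ on the complex ball of radius $4c_0|K|$. Its homogeneous Taylor terms therefore satisfy $|g_{K,i}(\xi)|\le(|\xi|/(4c_0|K|))^i$. Put $G^K=g(K+D)1_{|D|\le c_0|K|}$.

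\begin{lemma}\label{lem:osc}
Let $f$ be supported in $\overline B$, with $\|\p^\alpha f\|_{L^2}\le\mu^{|\alpha|}$ for $|\alpha|\le N$, where $\mu\ge N$. For large $|K|$, each of the quantities
\[
\Big|\int e^{iK\cdot x}f\,dx\Big|,\qquad\|e^{-iK\cdot x}G(e^{iK\cdot x}f)-G^Kf\|_1,\qquad\Big\|G^Kf-\sum_{i<N}g_{K,i}(D)f\Big\|_1
\]
is at most $(C\mu/|K|)^N$.
\end{lemma}

\begin{proof}
The first bound follows from $N$ integrations by parts. So does the bound for the contribution of the analytic kernel in Lemma~\ref{lem:G}(ii). It remains to compare three multipliers: $(g1_{|\cdot|\ge2k+1})(K+\xi)$, the symbol of $G^K$, and the Taylor polynomial. Considering $|\xi|\le c_0|K|$ and $|\xi|>c_0|K|$ separately, we see that they differ by at most $(C|\xi|/|K|)^N$. Plancherel's theorem concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cell}}

\textbf{Step 1 (The derivatives of $g$ are independent).}
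Let $\kappa=k/K_0$ and
\[
f(\xi)=K_0^{2s}g(K_0\xi)=\sum_{i\ge1}\kappa^{2s(i-1)}|\xi|^{-2si}.
\]
In case (B) only the first term is present. We claim that for real $P$ of degree at most $m$,
\begin{equation}\label{indep}
\max_{K\in\mathcal K}|(P(\p)f)(K/K_0)|\ge N^{-5m}|P| .
\end{equation}

Riesz's formula \cite{Ri} states that, for $a>n-2$ and $\xi_n>0$,
\begin{gather*}
|\xi|^{-a}=\mathsf c(a)\int_{\mathcal C}e^{i\eta\cdot\xi'-\omega\xi_n}\lambda^{\frac{a-n}2}\,d\eta\,d\omega,\\
\mathsf c(a)^{-1}=\pi^{\frac{n-2}2}2^{a-1}\Gamma(\tfrac a2)\Gamma(\tfrac{a+2-n}2).
\end{gather*}
Applying $\Delta^n$ multiplies the integrand by $\lambda^n$, and the resulting identity extends analytically to all $a>0$. Thus near $e_n$,
\begin{gather*}
\Delta^nf(\xi)=\int_{\mathcal C}e^{i\eta\cdot\xi'-\omega\xi_n}\varsigma(\lambda)\,d\eta\,d\omega,\\
\varsigma(\lambda)=\lambda^{s+\frac n2}\sum_{i\ge1}\mathsf c(2si)(\kappa\sqrt\lambda)^{2s(i-1)} .
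\end{gather*}
By Stirling's formula, the last series is absolutely bounded by $Ce^{C\kappa\sqrt\lambda}$.

The function $\varsigma$ is not identically zero. In case (S) this is because $\mathsf c(2si)\neq0$ for large $i$. In case (B), the hypothesis of Theorem~\ref{thm2} says exactly that $\mathsf c(2s)\ne0$. The first nonzero term of the series dominates when $\kappa\sqrt\lambda\le c$. So $\varsigma$ has constant sign on the part of $\mathcal C$ where $\kappa\omega\le c$, and $|\varsigma|\ge K_0^{-C}\ge e^{-m}$ on a fixed ball inside $\mathcal C$.

With $\tilde P(\zeta',\zeta_n)=P(-\zeta',\zeta_n)$ we have
\[
\tilde P(\p)\Delta^nP(\p)f(e_n)=\int_{\mathcal C}|P(i\eta,-\omega)|^2e^{-\omega}\varsigma(\lambda)\,d\eta\,d\omega .
\]
The region $\kappa\omega>c$ contributes at most $e^{-N}|P|^2$, since $\omega\ge N^9$ there. Hence the integral has modulus at least $C^{-m}|P|^2$.

Normalize $|P|=1$. Then $\phi=P(\p)f$ has a derivative of order at most $m+2n$ at $e_n$ of modulus at least $C^{-m}$. Also $|\phi|\le N^m$ on a fixed complex ball about $e_n$. Consider the Taylor polynomial of degree $10m$ of $y\mapsto\phi(e_n+N^{-2}y)$. It has a coefficient of modulus at least $N^{-4m}$, and the remainder is at most $N^{-18m}$ on $[0,1]^n$. Comparing its coefficients with its values on the grid proves \eqref{indep}.

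By duality and \eqref{scales}, there are real numbers $c_{K,\gamma}$ with $|c_{K,\gamma}|\lessapprox1$ such that, for $|\gamma|\le m$ and all polynomials $F$ of degree at most $m$,
\begin{equation}\label{span}
\sum_{K\in\mathcal K}c_{K,\gamma}\sum_{i\le m}g_{K,i}(D)F=(hD)^\gamma F .
\end{equation}

\textbf{Step 2 (Producing a given form).}
Use coordinates centered at $z$, and write $w=w_j$. For $|\alpha|,|\gamma|\le m$, choose a function $b_\alpha$, equal to $\beta(2x/h)$ times a real polynomial of degree at most $2m$, such that $\int b_\alpha P=(h\p)^\alpha P(0)$ whenever $\deg P\le2m$. After scaling, the Gram matrix of the monomials with this weight has inverse of norm at most $C^m$. So $\|b_\alpha\|_{C^l}\lessapprox1$. Put
\[
W_{\alpha\gamma}=b_\alpha\operatorname{Re}\sum_{K\in\mathcal K}i^{|\gamma|}c_{K,\gamma}e^{-iK\cdot x}.
\]

Let $F,F'\in\cP_z$ be unit vectors. We apply Lemma~\ref{lem:osc} with $\mu=CN^2/h$, as allowed by Markov's inequality. The points of $\mathcal K\cup(-\mathcal K)\cup\{0\}$ are at least $N^7/h$ apart, and $\beta(x/h)=1$ on the support of $b_\alpha$. So all terms with nonzero total frequency are negligible. By \eqref{span}, up to negligible errors,
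\begin{gather*}
\la W_{\alpha\gamma}F,F'\ra=0,\\
\la W_{\alpha\gamma}F,G(wF')\ra=\int b_\alpha F\,(h\p)^\gamma F'=(h\p)^\alpha\big[F\,(h\p)^\gamma F'\big](0).
\end{gather*}

Expand $\xi^\alpha\zeta^{\alpha'}=((\xi+\zeta)-\zeta)^\alpha\zeta^{\alpha'}$, and note that $\p^\gamma F'=0$ for $|\gamma|>m$. This writes each form $(h\p)^\alpha F(0)\,(h\p)^{\alpha'}F'(0)$ as a combination of the forms above, with coefficients at most $2^m$. We thus obtain a linear map $a\mapsto W^0(a)$, with $\|W^0(a)\|_{C^l}\lessapprox\|a\|$, such that up to negligible multiples of $\|a\|$,
\[
\la W^0(a)F,F'\ra=0,\qquad\la W^0(a)F,G(wF')\ra=-\tfrac12\la aF,F'\ra .
\]
Since $S_z=I-\tau Gw+O(\tau^{2-o(1)})$, for symmetric $a$ we get
\[
\tau^{-1}\pi_zS_z^tW^0(a)S_z\pi_z=a+O(\tau^{1-o(1)}\|a\|).
\]
The left side is therefore an invertible linear map on symmetric operators, with inverse of norm at most $2$. Composing $\tau^{-1}W^0$ with this inverse gives $W_z$.\qed

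\subsection{Proof of Proposition~\ref{prop:leak}}
Let $\|v\|_1=1$, and let $f$ be a unit vector of $L^2(B_{r_{j-1}})$. By duality, we must bound $\la(I+R_{\ge j}G)^{-1}R_{\ge j}Gf,v\ra$. The asserted bound is at least a fixed power of $\tau$, so negligible errors may be ignored. In particular we may discard the terms $R_i$ with $N_i>N^2$. Since $\delta_j/\delta_i$ is an integer, the remaining sum can be written as
\[
\tilde R=\sum_{K\in(2\pi/\delta)\mathbb Z^n}a_K(x)e^{iK\cdot x},
\]
where the $a_K$ are \emph{radial} and supported in $\{r'\le|x|\le1\}$, $r'=r-8d^2$.

Define
\[
[\phi]_p=\sum_{|\alpha|\le N}\frac{N^{-4|\alpha|}}{\alpha!}\|\p^\alpha\phi\|_{L^p},
\]
so that $[a\phi]_2\le[a]_\infty[\phi]_2$. The retained cutoffs satisfy $[\chi_i]_\infty\le C$. The Fourier coefficients of the periodic factor of $R_i$ have $\ell^1$ norm at most $C$ times its $C^{n+1}$ norm. Hence $\Sigma:=\sum_K[a_K]_\infty\lessapprox\tau$.

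Put $G^0=G$, and define
\[
f_K^0=a_KGf,\qquad f^{i+1}_K=-\sum_{K'}a_{K-K'}G^{K'}f^i_{K'},\qquad f_K=\sum_{i\ge0}f^i_K .
\]
By Lemma~\ref{lem:G}(i), $\sum_K[f^0_K]_2\le N^C\Sigma$. Fourier multipliers commute with derivatives. Using also Lemma~\ref{lem:G}(ii) for $K'=0$, we get $\sum_K[f^i_K]_2\le N^C(C\Sigma)^{i+1}$.

Apply Lemma~\ref{lem:osc} with $\mu=CN^5$ and $|K|\ge1/\delta$. It shows that $\phi=\sum_Ke^{iK\cdot x}f_K$ solves $(I+\tilde RG)\phi=\tilde RGf$ up to a negligible error. Together with (H2), it also shows that the terms with $K\ne0$ contribute negligibly to $\la\phi,v\ra$. It remains to estimate $\la f_0,v\ra=\la\Pi_\ell f_0,v\ra$.

Let $\vartheta=e^{-1/N}r'/r_{j-1}\in(1,2)$, and put $\|\phi\|_*=\sup_{\ell'}\vartheta^{\ell'}\|\Pi_{\ell'}\phi\|_{L^2}$. The operator $G$ and multiplication by $a_K$ commute with every $\Pi_{\ell'}$. For $K\ne0$,
\[
G^K=\sum_{i\ge0}g_{K,i}(D)1_{|D|\le c_0|K|}.
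\]
The $i$-th term has $L^2$ operator norm at most $4^{-i}$. It changes the angular degree by at most $i$, because $g_{K,i}$ is a polynomial of degree $i$ and the Fourier transform commutes with $\Pi_{\ell'}$. So the norm of $G^K$ with respect to $\|\cdot\|_*$ is at most $\sum_i(2i+1)2^{-i}$.

By Lemma~\ref{lem:G}(iv), $\|1_{B\setminus B_{r'}}Gf\|_*\le N^C$. Induction now gives $\sum_K\|f^i_K\|_*\le N^C(C\Sigma)^{i+1}$. Therefore, for $\ell\le N$,
\[
|\la f_0,v\ra|\lessapprox\tau\vartheta^{-\ell}\lessapprox\tau(r_{j-1}/r_j)^\ell,
\]
where the last step uses $e^{Cd^2N}\lessapprox1$.\qed

\end{document}
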